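# Syzygies, twisted potentials, and Amiot's question on 2-Calabi–Yau tilted algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite-dimensional algebras are endomorphism algebras of cluster-tilting objects in triangulated categories. The criterion involves only the syzygies of the simple modules. In characteristic zero we answer Amiot's question affirmatively for positively graded algebras coming from algebraic 2-Calabi–Yau categories. For a class that includes all algebras with homogeneous relations, we need no enhancement and we prove the converse of the Keller–Reiten theorem. In every positive characteristic we construct a 2-Calabi–Yau tilted algebra that is not the Jacobian algebra of any hyperpotential.

## 1. Introduction

Let $k$ be an algebraically closed field and $D=\operatorname{Hom}_k(-,k)$. Triangulated categories with a cluster-tilting object are assumed $k$-linear, Hom-finite and Krull–Schmidt. A basic object $T$ is *cluster-tilting* if
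$$\operatorname{add}T=\{X:\operatorname{Hom}(T,X[1])=0\}=\{X:\operatorname{Hom}(X,T[1])=0\}.$$
A triangulated category is *$d$-Calabi–Yau* ($d$-CY) if there are bifunctorial isomorphisms $\operatorname{Hom}(X,Y[d])\cong D\operatorname{Hom}(Y,X)$. A *2-CY tilted algebra* is the endomorphism algebra of a cluster-tilting object in a 2-CY category.

Keller and Reiten [KR, Prop. 2.1, Thm. 3.3] proved that a 2-CY tilted algebra is Gorenstein of dimension at most one and that its stable category of Cohen–Macaulay modules is 3-CY. Garcia Elsener and Schiffler [GS] showed that its non-projective indecomposable syzygies are characterized by $\tau M\cong\Omega^{-2}M$. Amiot proved that finite-dimensional Jacobian algebras are 2-CY tilted [A1], and asked whether every 2-CY tilted algebra is Jacobian [A2, Question 2.20]. We study her question, together with the problem of whether these properties of syzygies characterize the algebras.

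### Previous results

* Cluster-tilted algebras, and the 2-CY tilted algebras attached to Coxeter words, are Jacobian [BIRS].
* Keller and Liu [KL], using Van den Bergh's theorem [VdB], answered Amiot's question in characteristic zero when the category has a pseudo-compact dg enhancement with a Calabi–Yau structure in cyclic homology. Tomonaga [To] removed pseudo-compactness. The cyclic structure remains an additional hypothesis.
* Tomonaga [To] also proved that *algebraic* triangulated categories with a cluster-tilting object are the cluster categories of twisted Ginzburg algebras.
* Jasso and Muro [JM] characterized the *self-injective* endomorphism algebras of cluster-tilting objects in algebraic categories by twisted 4-periodicity. Amiot and Oppermann [AO] characterized 3-preprojective algebras by graded bimodule conditions.
* For *monomial* algebras, Garcia Elsener [GE] proved the converse of the Keller–Reiten theorem and answered Amiot's question.
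* Bobiński, Hartung and Schröer [BHS] proved that $\tau\Omega S\cong\Omega^{-1}S$, up to injective summands, for all simple $S$ exactly when the algebra is *$E$-symmetric*. This means $\dim\operatorname{Hom}(M,\tau M)=\dim\operatorname{Hom}(\tau^{-1}M,M)$ for all $M$. They also express the condition as an equivalence of one-sided presentation matrices.
* In positive characteristic, Ladkani [La] found 2-CY tilted algebras that have no potential. His examples are Jacobian algebras of *hyperpotentials*. So are all monomial 2-CY tilted algebras, in every characteristic (see [GE, BS]).

### New results

Write $\Lambda=F/I$, where $F$ is the completed path algebra of a finite quiver $Q$, $\mathfrak m$ is its arrow ideal, and $\mathfrak m^n\subseteq I\subseteq\mathfrak m^2$ for some $n$. Paths compose from left to right and modules are right modules. Let $S_i$ be the simple modules and $q_{ij}$ the number of arrows $i\to j$. "Generate" refers to closed ideals of $F$.

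A *twisted hyperpotential* with permutation $\pi$ (compare [BSW, To]) consists of a continuous automorphism $\sigma$ of $F$ with $\sigma(e_i)=e_{\pi i}$, and elements $r_a\in e_j\mathfrak m^2e_{\pi i}$ for the arrows $a:i\to j$, such that
$$\sum_a a\,r_a=\sum_a r_a\,\sigma(a).\tag{1}$$
For $\sigma=\mathrm{id}$ this is a reduced hyperpotential in Ladkani's sense. The cyclic derivatives $r_a=\partial_aW$ of a potential $W\in\mathfrak m^3$ are an example.

**Theorem A.** *In any characteristic, the following are equivalent for a permutation $\pi$ of the vertices.*

1. *$\Lambda\cong\operatorname{End}(T)$ for a cluster-tilting object $T=\bigoplus T_i$ in a triangulated category, where $T_i$ corresponds to $e_i$ and $\operatorname{Hom}(T,T_{\pi i}[2])\cong D(\Lambda e_i)$.*
2. *The same holds in an algebraic triangulated category.*
3. *For all $i,j$ we have $q_{\pi i,\pi j}=q_{ij}$, and $\tau\Omega S_i\cong\Omega^{-1}S_{\pi i}$ up to injective summands.*
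4. *$I$ is generated by a twisted hyperpotential with permutation $\pi$.*

*Every cluster-tilting object satisfies the condition in 1 for a unique $\pi$. In a 2-CY category, $\pi=\mathrm{id}$.*

So the formula of [GS], twisted by $\pi$ and imposed only on the radicals of the projectives, characterizes the endomorphism algebras of cluster-tilting objects. Categories without an enhancement give no additional algebras. By [BHS, Thm. 1], the case $\pi=\mathrm{id}$ gives exactly the $E$-symmetric algebras, so each of these comes from a cluster-tilting object. The equivalence 2 ⇔ 4 is Tomonaga's. The main new implication is 3 ⇒ 4.

A *positive grading* is a grading $\Lambda=\bigoplus_{n\ge0}\Lambda_n$ with $\Lambda_0$ semisimple. We then choose the arrows homogeneous, so that $I$ is homogeneous. The grading *has no bypasses* if, for each arrow $a:i\to j$, the space $e_i(\operatorname{rad}^2\Lambda)e_j$ vanishes in degree $\deg a$. This always holds for a grading by path length, and for every positive grading of a Schurian algebra.

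**Theorem B.** *Let $\operatorname{char}k=0$ and let $\Lambda$ be positively graded. The following are equivalent.*

1. *$\Lambda$ is the Jacobian algebra of a quiver with potential.*
2. *$\Lambda$ is the endomorphism algebra of a cluster-tilting object in an algebraic 2-CY category.*
3. *The first bimodule syzygy of $\Lambda$ is isomorphic to its transpose over $\Lambda^e$, up to projective summands.*

*If the grading has no bypasses, they are also equivalent to the following.*

4. *$\Lambda$ is 2-CY tilted, the category being arbitrary.*
5. *$\Lambda$ is Gorenstein of dimension at most one and $\underline{\mathrm{CM}}\,\Lambda$ is 3-CY.*

Only the algebra is assumed to be graded. We assume no grading on the category and no Calabi–Yau structure on an enhancement. Monomial algebras are graded by path length, so Theorem B contains the characteristic zero theorem of [GE].

**Theorem C.** *Let $\operatorname{char}k=p>0$. There is a positively graded algebra with $4p$ vertices, without loops or 2-cycles, that is the endomorphism algebra of a cluster-tilting object in an algebraic 2-CY category and is not the Jacobian algebra of any hyperpotential.*

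We do not settle Amiot's question in characteristic zero for algebras without a positive grading, nor for non-algebraic categories when the grading has bypasses. Theorem A applies in both cases. Propositions 4.1 and 4.2 need no grading.

## 2. Notation

Let $K$ be the span of the vertices, $V$ the span of the arrows, and $J=\operatorname{rad}\Lambda$. We identify $K=\Lambda/J$. Unadorned tensor products are over $K$. We write $M\sim N$ for isomorphism up to projective summands.

For $f\in\mathfrak m$, define $a^{-1}f$ and $fa^{-1}$ by deleting an initial, respectively final, arrow $a$, so that
$$f=\sum_a a\,(a^{-1}f)=\sum_a (fa^{-1})\,a .$$
A sum $\sum_{f=f'af''}$ runs over all occurrences of $a$ in the paths of $f$, counted with their coefficients.

Put $I_n=\sum_{s+t=n}\mathfrak m^sI\mathfrak m^t$. A family of elements of the spaces $e_iIe_j$ generates $I$ if and only if it spans $I/I_1$. Fix such a family $\mathcal R$ that gives a basis of $I/I_1$.

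The matrix $(a^{-1}\rho)$, with $a$ and $\rho\in\mathcal R$ starting at $i$, is a minimal projective presentation of $\Omega S_i=e_iJ$ (see [BK]). Hence the left module $\operatorname{Tr}(e_iJ)$ has no projective summands. It has minimal generators $\rho^\vee$, for $\rho\in\mathcal R\cap e_iI$, and relations
$$\sum_\rho (a^{-1}\rho)\,\rho^\vee=0\qquad(a\in Q_1).\tag{2}$$
Since $\Omega^{-1}S_j=D(Je_j)$, the syzygy condition in Theorem A says
$$\operatorname{Tr}(e_iJ)\sim Je_{\pi i}\quad\text{for all }i.\tag{3}$$
As $\operatorname{Tr}$ is an involution up to projective summands, (3) for $(\Lambda,\pi)$ is equivalent to (3) for $(\Lambda^{\rm op},\pi^{-1})$.

## 3. Proof of Theorem A

The implication 2 ⇒ 1 is trivial.

### 3.1. The permutation, and 1 ⇒ 3

Let $T$ be cluster-tilting in $\mathcal C$, with $\operatorname{End}T=\Lambda$. Every object is the cone of a morphism in $\operatorname{add}T$, and $H=\operatorname{Hom}(T,-)$ induces an equivalence $\mathcal C/[T[1]]\simeq\operatorname{mod}\Lambda$ [KR, KZ].

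Apply the same result to $T[2]$ in $\mathcal C^{\rm op}$. We obtain a duality $\Delta:\operatorname{mod}\Lambda\to\operatorname{mod}\Lambda^{\rm op}$ with $\Delta H=\operatorname{Hom}(-,T[2])$. It sends $H(T_j[2])$ to $\Lambda e_j$, so the $H(T_j[2])$ are the indecomposable injectives. This determines $\pi$. The autoequivalence $D\Delta$ sends $S_i$ to $S_{\pi i}$, so $q_{\pi i,\pi j}=q_{ij}$.

Choose $T^0\to T_i$ in $\operatorname{add}T$ inducing a projective cover of $e_iJ$. Choose triangles
$$X\to T^0\to T_i\to X[1],\qquad T^2\to T^1\to X\to T^2[1],$$
with $T^1,T^2\in\operatorname{add}T$. Then $H(X[1])=S_i$, and $HT^1\to HT^0$ is a projective presentation of $e_iJ$. Since $\operatorname{Hom}(T,T[1])=0$, the sequence
$$\operatorname{Hom}(T^0,T)\to\operatorname{Hom}(T^1,T)\to\operatorname{Hom}(T^2,T)\to\operatorname{Hom}(X[-1],T)\to0$$
is exact. Its last nonzero term is $\Delta S_i=DS_{\pi i}$. The cokernel of the first map is therefore both a transpose of $e_iJ$ and a syzygy of $DS_{\pi i}$. This proves (3).

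### 3.2. The implication 3 ⇒ 4

Put
$$Z=\bigoplus_i e_i(\mathfrak mI\cap I\mathfrak m)e_{\pi i}.$$
For $w\in Z$, all $a^{-1}w$ and $wa^{-1}$ lie in $I$. Call $w$ *left full* if the $a^{-1}w$ span $I/I_1$, and *right full* if the $wa^{-1}$ do.

**Lemma 3.1.** *If (3) holds, some $w\in Z$ is both left and right full.*

*Proof.* Choose a split monomorphism $\operatorname{Tr}(e_iJ)\to Je_{\pi i}$. For $\rho\in\mathcal R\cap e_iIe_j$, lift the image of $\rho^\vee$ to $y_\rho\in e_j\mathfrak me_{\pi i}$. The $y_\rho$ are linearly independent modulo $\mathfrak m^2$.

Set $w=\sum_{\rho\in\mathcal R}\rho\,y_\rho\in I\mathfrak m$. By (2), $a^{-1}w=\sum(a^{-1}\rho)y_\rho\in I$, so $w\in Z$. Moreover
$$wb^{-1}\equiv\sum_\rho(\text{coefficient of }b\text{ in }y_\rho)\,\rho\pmod{I_1}.$$
Hence $w$ is right full.

The same argument for $\Lambda^{\rm op}$ gives a left full $w'\in Z$. On the line through $w$ and $w'$, both fullness conditions are open and nonempty. So some point satisfies both. ∎

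**Lemma 3.2.** *Suppose $q_{\pi i,\pi j}=q_{ij}$ for all $i,j$, and let $w\in Z$ be left and right full. Then $I$ is generated by a twisted hyperpotential $(\sigma,r)$ with permutation $\pi$. If $\pi=\mathrm{id}$ and $a^{-1}w\equiv wa^{-1}\pmod{I_1}$ for all $a$, one can take $\sigma(a)\equiv a\pmod{\mathfrak m^2}$.*

*Proof.* Put $\ell_a=a^{-1}w$. The families $(\ell_a)_{a:i\to j}$ and $(wb^{-1})_{b:\pi i\to\pi j}$ have the same size, and both span $e_j(I/I_1)e_{\pi i}$. So there is an invertible matrix $(c_{ab})$ with $wb^{-1}\equiv\sum_ac_{ab}\ell_a\pmod{I_1}$. Define an automorphism $\sigma_1$ by $\sigma_1(e_i)=e_{\pi i}$ and $\sigma_1(a)=\sum_bc_{ab}b$. Under the last hypothesis, take $\sigma_1=\mathrm{id}$.

Consider pairs $(\sigma,r)$ with $r_a\equiv\ell_a\pmod{I_1}$ and $\sigma(a)\equiv\sigma_1(a)\pmod{\mathfrak m^2}$. Their error is
$$\varepsilon(\sigma,r)=\sum_a\bigl(ar_a-r_a\sigma(a)\bigr)\in\bigoplus_ie_iIe_{\pi i}.$$
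By construction $\varepsilon(\sigma_1,\ell)\in I_2$.

Suppose $\varepsilon(\sigma,r)\in I_n$ with $n\ge2$. Modulo $I_{n+1}$, the following changes act additively on the error.

* Adding $g\in I_{n-1}$ to $r_c$ adds $cg-g\sigma_1(c)$.
* Adding $y\in\mathfrak m^n$ to $\sigma(a)$ adds $-\ell_ay$.

Modulo $I_{n+1}$ the error is a linear combination of terms $u\ell_av\in e_iFe_{\pi i}$, where $u,v$ are paths of total length $n$. Changes of the first kind move the arrows of $u$ to the right end, one at a time. They replace the term by $\ell_a\,v\sigma_1(u)$. The element $v\sigma_1(u)\in\mathfrak m^n$ has the same endpoints as $\sigma(a)$, so a change of the second kind removes this term. We thus reach an error in $I_{n+1}$.

The successive corrections converge $\mathfrak m$-adically to a solution of (1). The limit $\sigma$ is an automorphism because its linear part is invertible. The limits $r_a$ lie in $I$ and span $I/I_1$. ∎

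The two lemmas prove 3 ⇒ 4.

### 3.3. The implication 4 ⇒ 2

This is due to Tomonaga [To], following Amiot's method [A1]. We include a short proof, which also identifies $\pi$.

Let $\Gamma$ be the completed graded path algebra with the following generators: the arrows $a:i\to j$ in degree $0$, arrows $a^*:j\to\pi i$ in degree $-1$, and arrows $t_i:i\to\pi i$ in degree $-2$. Set
$$da=0,\qquad da^*=r_a,\qquad dt_i=e_i\sum_a\bigl(aa^*-a^*\sigma(a)\bigr).$$
By (1), $d^2=0$. Also $H^0\Gamma=\Lambda$. Let $\mathfrak n$ be the arrow ideal of $\Gamma$, and put $(-)^\vee=\operatorname{RHom}(-,\Gamma)$.

*Simple modules.* The dg module $e_i\mathfrak n$ has a finite cell filtration. Its generators are the $a$ starting at $i$, the $b^*$ with $b$ ending at $i$, and $t_i$. So $S_i\simeq\operatorname{cone}(e_i\mathfrak n\to e_i\Gamma)$ is perfect.

In the dual of this cone, the cell dual to $t_i$ is a dg submodule $\Gamma e_{\pi i}[-3]$. The other cells are attached to it, up to sign, by the elements $t_i$, $a^*$ and $\sigma(b)$. These elements freely generate the left module $\mathfrak ne_{\pi i}$, because the linear part of $\sigma$ is invertible. Hence
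$$S_i^\vee\simeq (DS_{\pi i})[-3].\tag{4}$$
It follows that, on either side, the category $\operatorname{pvd}\Gamma$ of dg modules with finite-dimensional total cohomology lies in $\operatorname{per}\Gamma$. Also $(-)^\vee$ takes a finite-dimensional module in degree $n$ to one in degree $3-n$.

The top cohomology of a perfect dg module is finitely generated over $\Lambda$, and is therefore perfect. Truncating repeatedly, we see that all cohomology groups of a perfect module are finite-dimensional, and that its truncations are perfect. In particular $\operatorname{per}\Gamma$ is Hom-finite and Krull–Schmidt.

*The quotient.* The category $\mathcal C=\operatorname{per}\Gamma/\operatorname{pvd}\Gamma$ is algebraic. The maps $\tau_{\le-n}X\to X$ are cofinal among maps to $X$ with cone in $\operatorname{pvd}\Gamma$. So
$$\operatorname{Hom}_{\mathcal C}(X,Y)=\varinjlim_n\operatorname{Hom}(\tau_{\le-n}X,Y).\tag{5}$$

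Let $\mathcal F$ consist of the perfect $X$ with $H^{>0}X=0$ and $H^{>1}X^\vee=0$. Since $\Gamma$ is silting, $\mathcal F=\operatorname{add}\Gamma*\operatorname{add}\Gamma[1]$ [AI, Prop. 2.23]. If $N\in\operatorname{pvd}\Gamma$ lies in degrees $\le0$, then $\operatorname{Hom}(N,\Gamma[j])=0$ for $j\le2$, by (4). So (5) shows that $\mathcal F\to\mathcal C$ is fully faithful.

This functor is also dense. Given $X$, first replace it by $\tau_{\le0}X$. Put $N=\tau_{\ge2}X^\vee$ and $X'=(\tau_{\le1}X^\vee)^\vee$. In the triangle $N^\vee\to X\to X'\to N^\vee[1]$, the object $N^\vee\in\operatorname{pvd}\Gamma$ lies in degrees $\le1$. So $X'\in\mathcal F$, and $X\cong X'$ in $\mathcal C$.

Thus $\mathcal C$ is Hom-finite and Krull–Schmidt. The image $T$ of $\Gamma$ satisfies $\operatorname{End}T=\Lambda$, $\operatorname{Hom}(T,T[1])=0$ and $\mathcal C=\operatorname{add}T*\operatorname{add}T[1]$. So it is cluster-tilting.

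Finally, (4) and (5) give $\operatorname{Hom}_{\mathcal C}(T,T_{\pi i}[2])=\operatorname{Hom}(\Lambda,e_{\pi i}\Gamma[3])$. The functor $\operatorname{Hom}(-,e_{\pi i}\Gamma[3])$ is exact on $\operatorname{mod}\Lambda$. It is one-dimensional on $S_i$ and zero on the other simples. So it is represented by $D(\Lambda e_i)$. This completes the proof of Theorem A. ∎

## 4. From bimodule duality to potentials

Let $L=\ker(\Lambda\otimes\Lambda\to\Lambda)$ be the first bimodule syzygy. Its minimal projective presentation is
$$\Lambda\otimes k\mathcal R\otimes\Lambda\xrightarrow{\ d\ }\Lambda\otimes V\otimes\Lambda\to L\to0,\qquad d\rho=\sum_a\sum_{\rho=\rho'a\rho''}\rho'\otimes a\otimes\rho''.$$
The image of $d$ is $I/I^2$ [BK]. So $\sum u\otimes\rho\otimes v$ lies in $\ker d$ exactly when $\sum u\rho v\in I^2$, for any lifts of the $u,v$ to $F$.

The transpose $U=\operatorname{Tr}_{\Lambda^e}L$ has no projective summands. It has minimal generators $\rho^\vee$, and one relation for each arrow $a$:
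$$\sum_\rho\sum_{\rho=\rho'a\rho''}\rho''\rho^\vee\rho'=0.$$
Consequently, bimodule maps $U\to\Lambda\otimes\Lambda$ correspond to elements
$$\theta=\sum u\otimes\rho\otimes v\in\bigoplus_ie_i(\ker d)e_i.$$
The corresponding map is $g_\theta(\rho^\vee)=\sum v\otimes u$, summed over the terms with middle factor $\rho$.

Let $\ell_\theta(\rho)\in V$ be the component of $g_\theta(\rho^\vee)$ in $K\otimes V$. Call $\theta$ *nondegenerate* if the $\ell_\theta(\rho)$ are linearly independent.

For an automorphism $\sigma$ of $\Lambda$ fixing $K$, put
$$L_\sigma=\ker\bigl(\Lambda\otimes\Lambda\to\Lambda,\ v\otimes u\mapsto v\sigma(u)\bigr).$$
This bimodule is isomorphic to $L$ with its right action twisted by $\sigma$. It is generated by the elements $\sigma(a)\otimes1-1\otimes a$, and taking the component in $K\otimes V$ identifies its top with $V$. So a map $g_\theta:U\to L_\sigma$ is injective on tops exactly when $\theta$ is nondegenerate.

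The first two propositions hold in any characteristic and need no grading.

**Proposition 4.1.** *If $\Lambda=\operatorname{End}T$ for a cluster-tilting object in an algebraic 2-CY category, then $U\sim L$.*

*Proof.* We refine the relative Calabi–Yau duality of [KR] to bimodules. Write the category as the stable category of a Frobenius category $\mathcal E$, and let $\mathcal M\subseteq\mathcal E$ be the preimage of $\operatorname{add}T$. Regard $\Lambda$-modules as $\mathcal M$-modules that vanish on the projectives of $\mathcal E$.

Every $N\in\operatorname{mod}\Lambda$ has the form $\operatorname{Ext}^1_{\mathcal E}(-,X)|_{\mathcal M}$, and every module map is induced by a map in $\mathcal E$. Choose conflations $M_1\to M_0\to X$ and $X\to M^0\to M^1$ with $M_j,M^j\in\mathcal M$. They give a projective resolution
$$0\to\mathcal M(-,M_1)\to\mathcal M(-,M_0)\to\mathcal M(-,M^0)\to\mathcal M(-,M^1)\to N\to0 .$$
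Let $Y\in\mathcal M$. Since $\operatorname{Ext}^1_{\mathcal E}(\mathcal M,\mathcal M)=0$, the group $\operatorname{Ext}^n_{\mathcal M}(N,\mathcal M(-,Y))$ vanishes for $n\neq3$. For $n=3$ it is
$$\operatorname{Ext}^1_{\mathcal E}(X,Y)\cong D\operatorname{Ext}^1_{\mathcal E}(Y,X)=DN(Y),$$
naturally in $X$ and $Y$.

Take $N=D\Lambda$, with its left $\Lambda$-action. The bimodule complex $\operatorname{RHom}_{\mathcal M}(D\Lambda,\mathcal M)$ has cohomology in one degree only, so it is isomorphic to $\Lambda[-3]$. Put $P=\Lambda\otimes^{\mathbf L}_{\mathcal M}\Lambda$. By adjunction, and because $D\Lambda$ is perfect over $\mathcal M$, we get isomorphisms in $D(\Lambda^e)$:
$$\operatorname{RHom}_{\Lambda^e}(P,\Lambda^e)\cong\operatorname{RHom}_\Lambda(D\Lambda\otimes^{\mathbf L}_\Lambda P,\Lambda)\cong\operatorname{RHom}_{\mathcal M}(D\Lambda,\Lambda)\cong P[-3].$$

The cohomology of $P$ is finite-dimensional and $\operatorname{Tor}^{\mathcal M}_{>3}(K,K)=0$. So $P$ has a model $P_3\to P_2\to P_1\to P_0$ by finitely generated projective bimodules. We have $H^0P=\Lambda$. We also have $H^{-1}P=0$, because the ideal of maps factoring through projectives is idempotent. Hence $\operatorname{coker}(P_2\to P_1)\sim L$.

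By self-duality the same applies to the $\Lambda^e$-dual complex. Therefore $U\sim\operatorname{coker}(P_1^\vee\to P_2^\vee)\sim L$. ∎

For $f\in e_iFe_j$ and $g\in e_jFe_i$, put $D_a(g;f)=\sum_{f=f'af''}f''gf'$. Telescoping gives
$$\sum_a[a,D_a(g;f)]=fg-gf.\tag{6}$$

**Proposition 4.2.** *If $U\sim L$, then $I$ has generators $r_a\in e_jIe_i$, indexed by the arrows $a:i\to j$, such that*
$$\sum_a[a,r_a]\in I^2.\tag{7}$$

*Proof.* There is a split monomorphism $g_\theta:U\to L$, and $\theta=\sum u\otimes\rho\otimes v$ is then nondegenerate. Lift the $u,v$ to $F$. We have $\sum u\rho v\in I^2$. Since $g_\theta$ lands in $L$, we also have $\sum vu\in I$ for each fixed $\rho$.

Put $r_a=\sum D_a(\rho v;u)\in I$. By (6),
$$\sum_a[a,r_a]=\sum u\rho v-\sum\rho vu\in I^2 .$$
Modulo $I_1$, the coefficient of $\rho$ in $r_a$ is the coefficient of $a$ in $\ell_\theta(\rho)$. By nondegeneracy the $r_a$ span $I/I_1$. ∎

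Condition (7) is a noncommutative analogue of an almost closed 1-form. In commutative geometry, the zero scheme of such a form need not be a critical locus [PT]. A positive grading allows us to integrate it.

**Proposition 4.3.** *Let $\operatorname{char}k=0$, and let $I$ be homogeneous for positive degrees on the arrows. If $I$ has generators satisfying (7), then it is generated by the cyclic derivatives of a potential.*

*Proof.* Both $I_1$ and $I^2$ contain a power of $\mathfrak m$, so we may take the $r_a$ to be polynomials. Define a linear operator on the span of the cycles by
$$h_a(c)=\sum_{c=c'ac''}\deg(c')\,c''c'.$$
If $b$ is an arrow and $bu$ is a cycle of degree $n$, then directly from the definition
$$h_a(bu-ub)=\deg(b)\,\partial_a(bu)-n\,\delta_{ab}\,u.\tag{8}$$
For homogeneous $f\in e_iIe_j$ and $g\in e_jIe_i$,
$$h_a(fg)=\sum_{f=f'af''}\deg(f')\,f''gf'+\sum_{g=g'ag''}(\deg f+\deg g')\,g''fg'.$$
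Since $f,g\in\mathfrak m^2$, every term lies in $I_1$. So $h_a$ maps the homogeneous elements of $e_iI^2e_i$ into $I_1$.

Let $r_{a,n}\in I$ be the component of $r_a$ of degree $n-\deg a$. Set
$$W_n=\frac1n\sum_b\deg(b)\,b\,r_{b,n}.$$
By (7), $\sum_b[b,r_{b,n}]\in I^2$. So (8) gives
$$\partial_aW_n-r_{a,n}=\frac1n\,h_a\Bigl(\sum_b[b,r_{b,n}]\Bigr)\in I_1 .$$
Thus $W=\sum_nW_n$ satisfies $\partial_aW\equiv r_a\pmod{I_1}$, and its cyclic derivatives generate $I$. ∎

These propositions prove 2 ⇒ 3 ⇒ 1 in Theorem B. The implication 1 ⇒ 2 is Amiot's theorem [A1]; see [KY, Appendix] for the completed version.

**Corollary 4.4.** *Let $\operatorname{char}k=0$. Let $\mathcal C$ be an algebraic 2-CY category with a cluster-tilting object $T$ such that $\Lambda=\operatorname{End}T$ is self-injective and positively graded. Then $\mathcal C$ is triangle equivalent to the cluster category of a quiver with potential.*

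*Proof.* We have just shown that $\Lambda$ is the Jacobian algebra of some $(Q,W)$. Self-injectivity gives $T[2]\cong T$. By [JM, Thm. A], an algebraic triangulated category with such a cluster-tilting object is determined by $\Lambda$ and the invertible bimodule $\operatorname{Hom}(T[2],T)$. For both $\mathcal C$ and $\mathcal C_{(Q,W)}$, this bimodule is the inverse of $D\Lambda$. ∎

## 5. The converse of the Keller–Reiten theorem

In Theorem B, 2 ⇒ 4 is trivial and 4 ⇒ 5 is the Keller–Reiten theorem. It remains to prove 5 ⇒ 3. In this section $\operatorname{char}k=0$.

A 3-CY duality is the same as a family of linear forms $\operatorname{tr}_X:\operatorname{Hom}(X,X[3])\to k$ that give perfect pairings and satisfy
$$\operatorname{tr}_X(gf)=\operatorname{tr}_Y(f[3]\,g)\qquad(f:X\to Y,\ g:Y\to X[3]).\tag{9}$$
We first make this family compatible with the shift. The diagram argument below is adapted from Van den Bergh's appendix to [Bo].

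**Lemma 5.1.** *In a Hom-finite Krull–Schmidt 3-CY category, the family can be chosen so that $\operatorname{tr}_{X[1]}(f[1])=\operatorname{tr}_X(f)$.*

*Proof.* Put $\operatorname{tr}'_X(f)=\operatorname{tr}_{X[1]}(f[1])$. This family also satisfies (9). Taking $g=\mathrm{id}$ in (9) gives $\operatorname{tr}'''=\operatorname{tr}$. So $\operatorname{tr}+\operatorname{tr}'+\operatorname{tr}''$ is shift invariant, and we must arrange that it is nondegenerate.

For indecomposable $X$, define $\omega_X:X\to X[3]$ by requiring that $\varphi\mapsto\operatorname{tr}_X(\omega_X\varphi)$ be the residue map $\operatorname{End}X\to k$. By duality, $\omega_X$ factors through every nonzero $f:X\to Y$. Also $f[3]\omega_X=0$ unless $f$ is a split monomorphism. A family satisfying (9) is therefore nondegenerate if it is nonzero on every $\omega_X$.

The map $\omega_X[1]$ is a multiple of $\omega_{X[1]}$. It suffices to arrange $\operatorname{tr}'_X(\omega_X)=1$ for all $X$. Then $\omega_X[1]=\omega_{X[1]}$, and the invariant family takes the value $3$ on each $\omega_X$.

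Suppose first that some nonzero $f:X\to Y$ is not a split monomorphism. Complete it to a triangle $X\xrightarrow fY\xrightarrow gZ\xrightarrow hX[1]$, and write $\omega_X=sf$. Since $f[3]sf=0$, we have $f[3]s=ug$ for some $u$. Complete $(s,u)$ to a morphism from the triangle $(g,h,-f[1])$ to the triangle $(f[3],g[3],-h[3])$. This gives $v$ with $vh=g[3]u$ and $h[3]v=\omega_X[1]$. By (9),
$$\operatorname{tr}'_X(\omega_X)=\operatorname{tr}_Z(vh)=\operatorname{tr}_Z(g[3]u)=\operatorname{tr}_Y(ug)=\operatorname{tr}_X(sf)=1 .$$

Otherwise $\operatorname{End}X=k$, $X\cong X[3]$, and there are no nonzero maps between $X$ and any other indecomposable. The same holds for the shifts of $X$. We may rescale the trace on each such object independently.

If $X[1]\not\cong X$, rescale the traces on $X[1]$ and $X[2]$ to be the transports of $\operatorname{tr}_X$. This is consistent because $\operatorname{tr}'''=\operatorname{tr}$. If $\epsilon:X\to X[1]$ is an isomorphism, then (9) with $f=\epsilon$ and $g=\epsilon[2]\epsilon[1]$ already gives $\operatorname{tr}'_X=\operatorname{tr}_X$. ∎

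**Lemma 5.2.** *Assume condition 5 of Theorem B. Then $I$ is generated by a twisted hyperpotential with $\pi=\mathrm{id}$ and $\sigma(a)\equiv a\pmod{\mathfrak m^2}$.*

*Proof.* Identify $\underline{\mathrm{CM}}\,\Lambda$ with the singularity category $\mathcal D$. Since the Gorenstein dimension is at most one, the map $\operatorname{Ext}^n_\Lambda(K,K)\to\operatorname{Hom}_{\mathcal D}(K,K[n])$ is surjective for $n=1$ and bijective for $n\ge2$ [Bu, §6.3]. So Lemma 5.1 gives a linear form $\operatorname{tr}$ on $\operatorname{Ext}^3_\Lambda(K,K)$ with two properties:

* $\operatorname{tr}(\alpha\beta)=\operatorname{tr}(\beta\alpha)$ whenever the degrees add up to $3$;
* for each nonzero $\xi\in\operatorname{Ext}^2$ there is $\alpha\in\operatorname{Ext}^1$ with $\operatorname{tr}(\alpha\xi)\ne0$.

Compute the Yoneda algebra from the dual of the bar complex $(J^{\otimes n},\partial)$, with the concatenation product. The functionals $\alpha_a$, "coefficient of $a$", form a basis of $\operatorname{Ext}^1$. We have $\operatorname{Ext}^2=D(I/I_1)$: if $\tilde\xi$ is a linear extension of $\xi$ to $\mathfrak m$, then $\xi$ is represented by the cocycle $f\otimes g\mapsto\tilde\xi(fg)$.

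The form $\operatorname{tr}$ is evaluation on a 3-cycle. This cycle can be taken in $\bigoplus e_iJ^{\otimes3}e_i$, since $\operatorname{tr}$ commutes with the idempotents. Lift it to $z\in\bigoplus e_i\mathfrak m^{\otimes3}e_i$. Then $\partial z=A-B$, with $A\in\bigoplus e_iI\otimes\mathfrak me_i$ and $B\in\bigoplus e_i\mathfrak m\otimes Ie_i$. Multiplication kills $\partial z$, so $A$ and $B$ have the same product
$$w\in\bigoplus_ie_i(I\mathfrak m\cap\mathfrak mI)e_i .$$
Applying $\tilde\xi\otimes\alpha_a$ and $\alpha_a\otimes\tilde\xi$ to $\partial z=A-B$ gives
$$\operatorname{tr}(\xi\alpha_a)=\xi(wa^{-1}),\qquad \operatorname{tr}(\alpha_a\xi)=\xi(a^{-1}w).$$
By the two properties of $\operatorname{tr}$, we have $wa^{-1}\equiv a^{-1}w\pmod{I_1}$, and $w$ is left and right full. Now apply Lemma 3.2. ∎

**Lemma 5.3.** *Let $I$ be generated by a twisted hyperpotential $(\sigma,r)$ with $\pi=\mathrm{id}$. Then $\sigma(I)=I$, and $L_\sigma\cong U\oplus P$ for a projective bimodule $P$.*

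*Proof.* Put $D^\sigma_b(g;f)=\sum_{f=f'bf''}f''g\,\sigma(f')$. It satisfies
$$D^\sigma_b(g;f_1f_2)=D^\sigma_b(f_2g;f_1)+D_b^\sigma(g\sigma(f_1);f_2).$$
Apply $D^\sigma_b(1;-)$ to (1). The terms $D^\sigma_b(\sigma(a);r_a)$ cancel, leaving
$$r_b=\sum_aD^\sigma_b(\sigma(r_a);\sigma(a))\in\sigma(I).$$
So $I\subseteq\sigma(I)$. Equality holds because the two ideals have the same finite codimension.

Lift the class of $r_a$ in $I/I^2$ to $\tilde r_a\in\Lambda\otimes k\mathcal R\otimes\Lambda$, with the same endpoints. Set $\theta=\sum_a(a\tilde r_a-\tilde r_a\sigma(a))$. By (1), $d\theta=0$. A term $u\otimes\rho\otimes v$ of $\tilde r_a$ contributes $v\otimes au-v\sigma(a)\otimes u$ to $g_\theta(\rho^\vee)$, and this lies in $L_\sigma$. Since the $r_a$ span $I/I_1$, $\theta$ is nondegenerate.

Hence $g_\theta$ extends to a surjection $g:U\oplus P\to L_\sigma$ that is bijective on tops, with $P$ projective. Tensor $g$ on the right with the simple left module at $i$. By (2) we obtain a surjection
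$$\operatorname{Tr}(e_iJ)\oplus(\text{projective})\to Je_i$$
that is bijective on tops. By Theorem A, (3) holds. Comparing tops, the two sides are isomorphic, so this surjection is bijective.

Finally, $L_\sigma$ is projective as a right module, so $g$ splits as a map of right modules. Therefore $(\ker g)\otimes_\Lambda K=0$, and $\ker g=0$. ∎

**Proof of 5 ⇒ 3 in Theorem B.** Let $G$ be the unipotent algebraic group of automorphisms of $\Lambda$ that fix $K$ and act trivially on $J/J^2$. Lemmas 5.2 and 5.3 give $\sigma\in G$ with $L_\sigma\cong U\oplus P$.

The subgroup $G_0=\{h\in G:L_h\cong L\}$ is constructible, hence closed. It is connected, being unipotent in characteristic zero. We have $L_{\sigma'}\cong L_\sigma$ if and only if $\sigma'\in G_0\sigma$.

The grading defines an action of $\mathbb G_m$ on $\Lambda$. Twisting both actions by $\gamma\in\mathbb G_m$ preserves the isomorphism classes of $L$, $U$ and $P$. It takes $L_h$ to $L_{\gamma^{-1}h\gamma}$ for every $h\in G$. So $\mathbb G_m$ normalizes $G_0$, and $\gamma^{-1}\sigma\gamma\in G_0\sigma$.

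Inside $G\rtimes\mathbb G_m$, it follows that $\sigma\mathbb G_m\sigma^{-1}$ and $\mathbb G_m$ are maximal tori of the connected solvable group $G_0\rtimes\mathbb G_m$. They are conjugate by some $h\in G_0$ [Bor, Thm. 10.6]. Then $h\sigma\in G$ normalizes $\mathbb G_m$. It therefore centralizes $\mathbb G_m$, since their commutators lie in $G\cap\mathbb G_m=1$.

So $h\sigma$ preserves degrees. For an arrow $a:i\to j$, the element $h\sigma(a)-a$ lies in $e_iJ^2e_j$ and has degree $\deg a$. There are no bypasses, so $h\sigma=\mathrm{id}$. Hence $L\cong L_\sigma\cong U\oplus P$. This completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

Let $\operatorname{char}k=p>0$. Let $Q$ have vertices $1,\dots,4p$ and arrows
$$x_i,y_i:i\to i+1\quad(1\le i<4p),\qquad z_i:i+2\to i\quad(1\le i\le 4p-2).$$
For a word $u$ in $x,y,z$, let $e_iu$ be the corresponding path starting at $i$, or $0$ if that path leaves $Q$. Let $\Lambda=F/I$, where $I$ is generated by all the elements
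$$e_i(xy-yx),\qquad e_i(xz-zx),\qquad e_i(yz-zy-x^{2p-1}z^p).\tag{10}$$
These relations are homogeneous for the positive degrees $\deg x=\deg z=1$ and $\deg y=3p-2$.

Modulo (10), the uncompleted path algebra is spanned by the paths $e_iy^\beta x^\alpha z^\gamma$. Only finitely many of them stay in $Q$. So the quotient is finite-dimensional and positively graded, and completion does not change it.

### 6.1. The algebra is 2-CY tilted

Consider the Ore extension
$$S=k[x,z][\,y;\ x^{2p-1}z^p\,\partial/\partial z\,].$$
Give $x,y,z$ the *weights* $1,1,-2$. We claim that $S$ is perfect over $S^e$, and that $\operatorname{RHom}_{S^e}(S,S^e)\cong S[-3]$ compatibly with weights.

In $S^e$ put $X=x\otimes1-1\otimes x$, and define $Y,Z$ in the same way. The element $X$ is central and regular. In $E=S^e/(X)$ we have
$$YZ-ZY=x^{2p-1}(z^p\otimes1-1\otimes z^p)=x^{2p-1}Z^p .$$
Here we use the characteristic. With $Y'=Y-x^{2p-1}Z^{p-1}$, we obtain a complex of left $E$-modules
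$$0\to E\xrightarrow{\,1\mapsto(Y',-Z)\,}E^2\xrightarrow{\,(u,v)\mapsto uZ+vY\,}E .$$
Its last cokernel is $S$.

Filter by degree in $y$. Both this complex and its dual become Koszul complexes of the regular sequence $Y,Z$ in a polynomial ring. So the complex resolves $S$. Its dual has cohomology only in degree $2$, equal to
$$E/(Y'E+ZE)=E/(YE+ZE)\cong S.$$
Passing from $E$ to $S^e$ raises the cohomological degree by one. The total shift of weights is $1+1-2=0$. This proves the claim.

Reduce the weights modulo $4p+2$, and form the covering algebra
$$B=\bigoplus_{i,j\in\mathbb Z/(4p+2)}S_{j-i}.$$
The functor $M\mapsto\bigoplus M_{j-i}$ on graded bimodules is exact. It takes finitely generated free bimodules to projective ones and commutes with their duals. So $B$ is perfect over $B^e$ and bimodule 3-CY.

Let $e$ be the sum of the idempotents at the vertices $4p+1$ and $4p+2$. Then $B/BeB=\Lambda$. The derived quotient of $B$ by $e$ is a dg algebra $\Gamma$ with $H^{>0}\Gamma=0$, $H^0\Gamma=\Lambda$ and $\Gamma\otimes_B^{\mathbf L}\Gamma\cong\Gamma$ [KaY, Prop. 2.10]. So the diagonal bimodule of $\Gamma$ is the base change of that of $B$. Base change preserves perfect bimodules and their duals, so $\Gamma$ is homologically smooth and bimodule 3-CY (compare [Ke, Prop. 3.10]).

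Amiot's theorem [A1, Thm. 2.1] applies to any smooth bimodule 3-CY dg algebra with $H^{>0}=0$ and finite-dimensional $H^0$. It shows that $\operatorname{per}\Gamma/\operatorname{pvd}\Gamma$ is Hom-finite and 2-CY, with a cluster-tilting object whose endomorphism algebra is $\Lambda$.

### 6.2. The algebra has no hyperpotential

Suppose that $\Lambda$ is the Jacobian algebra of a hyperpotential $(r'_a)$ on some quiver, with completed path algebra $F'$. We first transfer the hyperpotential to our presentation.

A constant term in some $r'_a$ kills a vertex, which we delete. The linear terms form a symmetric matrix. After a linear change of arrows, this matrix is nondegenerate on a set of arrows $u$ and zero on the remaining arrows $v$. The quotient of $F'$ by the $r'_u$ is the completed path algebra on the $v$. The images of the $r'_v$ form a hyperpotential without linear terms, with the same Jacobian algebra.

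We may therefore assume there is an isomorphism $\phi:F'\to F$ that takes the Jacobian ideal to $I$. Put $r_b=\sum_aD_b(\phi(r'_a);\phi(a))$. By (6), this is a hyperpotential on $Q$. Modulo $I_1$ it differs from $(\phi(r'_a))$ by an invertible matrix, so it generates $I$.

The element $w=\sum a\,r_a=\sum r_a\,a$ is invariant under rotation of cycles. Say that a path has *content* $x^\alpha z^\beta$ if it is a rearrangement of that word. Let $c(a)$ be the sum of the coefficients in $w$ of the cycles of content $x^{2p}z^p$ that begin with $a$. Put $m=2p$.

**Step 1: $c(x_m)=c(z_{m-1})+c(z_m)$.** The coefficients of $w$ are constant on rotation orbits. Consider the orbit of a power of a primitive cycle $u$ that contains no $y$. The number of its members that begin with $a$ is the number of occurrences of $a$ in $u$. The cycle $u$ crosses the gap between $m$ and $m+1$ equally often in both directions. It crosses upwards along $x_m$, and downwards along $z_{m-1}$ or $z_m$. This proves the identity.

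**Step 2: $c(z_{m-1})=c(z_m)=0$.** Let $i\in\{m-1,m\}$. Every rearrangement of $x^{2p}z^{p-1}$ starting at $i$ stays in $Q$. So the sum of the coefficients of these paths vanishes on multiples of $xz-zx$. It also vanishes on multiples of the other relations in (10), whose terms contain either $y$ or $p$ letters $z$. Hence it vanishes on $r_{z_i}\in e_iIe_{i+2}$.

**Step 3: $c(x_m)$ is minus the coefficient of $yz$ in $r_{x_m}$.** Every rearrangement of $x^{2p-1}z^p$ starting at $m+1$ stays in $Q$. On $e_{m+1}Fe_m$, consider the sum of the coefficients of these paths and of the path $yz$. This functional vanishes on multiples of the first two relations in (10), and on proper multiples of the third. On the third relation itself its value is $1-1=0$. So it vanishes on $r_{x_m}$.

By the three steps, the cycle $x_my_{m+1}z_m$ has coefficient zero in $w$. By rotation, $x_my_{m+1}$ has coefficient zero in $r_{z_m}$.

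All the $r_a$ lie in $\mathfrak m^2$, and $r_{z_m}$ is the only one that runs from $m$ to $m+2$. So $x_my_{m+1}$ has coefficient zero in every element of the ideal they generate. This contradicts $e_m(xy-yx)\in I$, and proves Theorem C. ∎

## References

[AI] T. Aihara, O. Iyama, *Silting mutation in triangulated categories*, J. London Math. Soc. 85 (2012).

[A1] C. Amiot, *Cluster categories for algebras of global dimension 2 and quivers with potential*, Ann. Inst. Fourier 59 (2009).

[A2] C. Amiot, *On generalized cluster categories*, in Representations of Algebras and Related Topics, EMS, 2011.

[AO] C. Amiot, S. Oppermann, *Higher preprojective algebras and stably Calabi–Yau properties*, arXiv:1307.5828.

[BHS] G. Bobiński, C. Hartung, J. Schröer, *E-symmetric algebras II*, arXiv:2611.13889.

[BS] G. Bobiński, J. Schröer, *E-symmetric algebras I*, arXiv:2610.17070.

[Bo] R. Bocklandt, *Graded Calabi Yau algebras of dimension 3*, with an appendix by M. Van den Bergh, J. Pure Appl. Algebra 212 (2008).

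[BSW] R. Bocklandt, T. Schedler, M. Wemyss, *Superpotentials and higher order derivations*, J. Pure Appl. Algebra 214 (2010).

[Bor] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BIRS] A. Buan, O. Iyama, I. Reiten, D. Smith, *Mutation of cluster-tilting objects and potentials*, Amer. J. Math. 133 (2011).

[Bu] R.-O. Buchweitz, *Maximal Cohen–Macaulay Modules and Tate Cohomology*, Math. Surveys Monogr. 262, AMS, 2021.

[BK] M. C. R. Butler, A. D. King, *Minimal resolutions of algebras*, J. Algebra 212 (1999).

[GE] A. Garcia Elsener, *Monomial Gorenstein algebras and the stably Calabi–Yau property*, arXiv:1807.07018.

[GS] A. Garcia Elsener, R. Schiffler, *On syzygies over 2-Calabi–Yau tilted algebras*, arXiv:1601.03988.

[JM] G. Jasso, F. Muro, *The derived Auslander–Iyama correspondence*, with an appendix by B. Keller, arXiv:2208.14413.

[KaY] M. Kalck, D. Yang, *Relative singularity categories I: Auslander resolutions*, Adv. Math. 301 (2016).

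[Ke] B. Keller, *Deformed Calabi–Yau completions*, J. Reine Angew. Math. 654 (2011).

[KL] B. Keller, J. Liu, *On Amiot's conjecture*, arXiv:2311.06538.

[KR] B. Keller, I. Reiten, *Cluster-tilted algebras are Gorenstein and stably Calabi–Yau*, Adv. Math. 211 (2007).

[KY] B. Keller, D. Yang, *Derived equivalences from mutations of quivers with potential*, Adv. Math. 226 (2011).

[KZ] S. Koenig, B. Zhu, *From triangulated categories to abelian categories: cluster tilting in a general framework*, Math. Z. 258 (2008).

[La] S. Ladkani, *2-CY-tilted algebras that are not Jacobian*, arXiv:1403.6814.

[PT] R. Pandharipande, R. P. Thomas, *Almost closed 1-forms*, Glasgow Math. J. 56 (2014).

[To] R. Tomonaga, *Auslander correspondence for higher stable dg categories and cluster Morita theory*, arXiv:2608.30740.

[VdB] M. Van den Bergh, *Calabi–Yau algebras and superpotentials*, Selecta Math. 21 (2015).
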